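\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\Orth}{\mathrm O}
\newcommand{\tO}{\widetilde{\mathrm O}^+}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title{Free algebras of orthogonal modular forms in dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all finite index subgroups of orthogonal groups of lattices of signature $(2,n)$, $n\geq 5$, whose algebra of modular forms is free. No condition is imposed on the lattice or on the subgroup. There are exactly 79 conjugacy classes, and they are distinguished by the weights of the generators. Five of them are exceptional, and we construct these from families of elliptic K3 surfaces. We also prove that for $n\geq5$ a reflection group has a free algebra if and only if its Weyl chamber at every zero-dimensional cusp is a simplex. This criterion is false for $n=4$.
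\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an even lattice of signature $(2,n)$ with $n\geq3$, and let $\Gamma$ be a finite index subgroup of $\Orth^+(M)$. The modular forms for $\Gamma$ of integral weight and trivial character form a finitely generated graded algebra $M_*(\Gamma)$ \cite{BB66}. A finite linear group has a free algebra of invariants exactly when it is generated by reflections \cite{ST54,Che55}. For $\Gamma$ this condition is necessary but far from sufficient. Igusa \cite{Igu62} found the first free algebra $M_*(\Gamma)$, and further examples appear in \cite{FS07,Vin10,HU14,Vin18,WW20,Wan21b,WW23}.

Three general classification results are known. Vinberg and Shvartsman \cite{VS17} proved that $M_*(\Gamma)$ is never free for $n>10$. Wang \cite{Wan21} showed that exactly 26 groups have a free algebra, under two hypotheses: $M$ splits two hyperbolic planes, and $\Gamma$ contains the discriminant kernel $\tO(M)$. Of these groups, 22 have $n\geq5$. Recently Li and Wang \cite{LW26} proved, by bounding the covolume, that there are finitely many conjugacy classes without these hypotheses. We remove both hypotheses and give the full list for $n\geq5$. Conjugacy is taken in the real orthogonal group $\Orth_{2,n}$.

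\begin{theorem}\label{mth1}
Let $M$ be any even lattice of signature $(2,n)$ with $n\geq5$, and let $\Gamma<\Orth^+(M)$ be any subgroup of finite index. Then $M_*(\Gamma)$ is free if and only if $\Gamma$ is conjugate to one of the following groups.
\begin{itemize}
\item[(A)] A group generated by reflections which lies between $\tO(N)$ and $\Orth^+(N)$, where $N$ is one of the $17$ lattices
\begin{align*}
&2U\oplus L(-1), && L=A_3,\dots,A_7,\ D_4,\dots,D_8,\ E_6,E_7,E_8,\\
&U\oplus U(2)\oplus L(-1),\quad 2U(2)\oplus L(-1), && L=A_3,D_4.
\end{align*}
\item[(B)] One of five exceptional groups, whose algebras have generators of weights
\begin{align*}
n=5:&\quad (2,2,2,3,3,4),\quad (2,2,3,4,5,6),\quad (2,3,4,4,5,6),\\
n=6:&\quad (2,2,2,2,3,3,4),\quad (2,2,3,4,4,5,6).
\end{align*}
\end{itemize}
There are exactly $79$ conjugacy classes, namely $33,32,3,4,4,3$ for $n=5,6,7,8,9,10$. Each class is determined by the weights of the generators.
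\end{theorem}

In particular, Wang's list is unconditionally complete for $n\geq7$. The algebras in (A) are obtained from known ones by taking invariants. We have not found those in (B) in the literature.

For an isotropic vector $c\in M\otimes\QQ$, let $W_c$ be the group generated by the reflections in $\Gamma$ which fix $c$. It acts on the $(n-1)$-dimensional hyperbolic space attached to $c^\perp/c$. We call $\Gamma$ \emph{simplicial} if, for every $c$, the chamber of this action is a simplex of finite volume. By \cite{VS17}, a group with a free algebra is simplicial. We prove the converse.

\begin{theorem}\label{mth2}
For $n\geq5$, the algebra $M_*(\Gamma)$ is free if and only if $\Gamma$ is simplicial and generated by reflections. For $n=4$ there is a simplicial group generated by reflections whose algebra is not free.
\end{theorem}

Thus the range $n\geq5$ is optimal in Theorem \ref{mth2}. We do not classify the free algebras for $n=3,4$, and that problem remains open.

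As in \cite{Wan21}, we attach a finite root system to an isotropic plane $P$. We do not use Borcherds products, since the converse theorem for them needs hypotheses on $M$ and $\Gamma$. Instead we observe that every vector is orthogonal to some line in $P$, so a reflection group is determined by the groups $W_c$ with $c\in P$. In the simplicial case each $W_c$ has only one wall which is not seen in $P^\perp$. Comparing these walls at adjacent cusps determines $\Gamma$.

Section \ref{sec:pre} fixes notation and states the known results that we use. In \S\ref{sec:nec} we describe a simplicial group at its cusps, and in \S\ref{sec:class} we classify the simplicial reflection groups. In \S\ref{sec:con} we construct the free algebras and finish both proofs.

\section{Modular forms and reflections}\label{sec:pre}

\subsection{Modular forms}
An \emph{arithmetic group} will mean a finite index subgroup of some $\Orth^+(M)$. Let $\cL$ be a component of $\{z\in M\otimes\CC:(z,z)=0,\ (z,\bar z)>0\}$. It is the product of $\CC^*$ and a contractible domain. A function $F$ on $\cL$ has \emph{weight} $k$ if $F(tz)=t^{-k}F(z)$, and $M_k(\Gamma)$ consists of the $\Gamma$-invariant holomorphic functions of weight $k$. By \cite{BB66}, the maximal spectrum $X_\Gamma$ of $M_*(\Gamma)$ is a normal cone. It contains $\cL/\Gamma$, with complement of dimension at most $2$. We write $\pi:\cL\to X_\Gamma$ for the natural map.

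\begin{theorem}[{\cite[Proposition 3.3, Theorem 3.5]{Wan21}}]\label{th:Wang}
Suppose that $M_*(\Gamma)$ is freely generated in weights $k_0,\dots,k_n$. Then $\Gamma$ is generated by reflections, and the reduced equation of the branch divisor of $\pi$ has weight $2(n+\sum k_i)$.
\end{theorem}

\begin{theorem}[{\cite{FS07,HU14,WW20,WW23}; see \cite[Tables 1, 2]{WW23}}]\label{th:known}
For each of the $17$ lattices $N$ of Theorem \ref{mth1}, the group $\tO(N)$ is generated by the reflections in vectors of norm $-2$, and its algebra is free. If $L=A_3$ or $D_4$, the algebra of $\Orth^+(N)$ is also free, and the weights are those in Table \ref{tab:weights}. The algebras of $\Orth^+(2U\oplus4A_1(-1))$ and $\Orth^+(2U\oplus2A_1(-1))$ are free, with weights $4,4,6,6,8,10,12$ and $4,6,8,10,12$.
\end{theorem}

\begin{table}[ht]
\small
\caption{The last two columns are explained in \S\ref{sec:standard}.}\label{tab:weights}
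\begin{tabular}{llllr}
$N$ & weights for $\tO(N)$ & weights for $\Orth^+(N)$ & $G$ & classes\\ \hline
$2U\oplus A_3(-1)$ & 4,6,8,9,10,12 & 4,6,8,10,12,18 & $A_1[9]$ & 2\\
$U\oplus U(2)\oplus A_3(-1)$ & 2,4,4,4,5,6 & 2,4,6,8,10,12 & $A_2[4]\times A_1[5]$ & 6\\
$2U(2)\oplus A_3(-1)$ & 2,2,2,2,2,3 & 4,6,6,8,10,12 & $A_5[2]\times A_1[3]$ & 22\\
$2U\oplus D_4(-1)$ & 4,6,8,8,10,12,18 & 4,6,10,12,16,18,24 & $A_2[8]$ & 3\\
$U\oplus U(2)\oplus D_4(-1)$ & 2,4,4,4,4,6,10 & 2,6,8,10,12,16,20 & $A_4[4]$ & 7\\
$2U(2)\oplus D_4(-1)$ & 2,2,2,2,2,2,6 & 4,6,10,12,16,18,24 & $E_6[2]$ & 21
\end{tabular}
\end{table}

\begin{theorem}[\cite{VS17}]\label{th:VS}
The quotient of the future tube by an arithmetic group of affine automorphisms is smooth at infinity if and only if the group is generated by reflections and the chamber of its linear part is a simplicial cone.
\end{theorem}

\subsection{Roots}
To give roots positive norm we work in $V=M(-1)\otimes\QQ$, and we write $v^2=(v,v)$. Rescaling the form by a positive rational number changes neither $\Gamma$ nor $M_*(\Gamma)$. A \emph{root} is a vector $r\in V$ with $r^2>0$ whose reflection $\sigma_r$ lies in $\Gamma$. Its \emph{mirror} is $\cL\cap r^\perp$. For two roots the trace of $\sigma_r\sigma_s$ is an integer, so $4(r,s)^2/(r^2s^2)\in\ZZ$. Hence
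\begin{equation}\label{eq:int}
(r,s)\in\ZZ\quad\text{if } r^2=2,\ s^2\in\{1,2\},\qquad (r,s)\in\tfrac12\ZZ\quad\text{if } r^2=s^2=1.
\end{equation}
For $c$ isotropic and $a\perp c$, the Eichler transvection is
$$T(c,a):v\mapsto v-(a,v)c+(c,v)a-\tfrac12a^2(c,v)c.$$
For a root $r\perp c$ we have
\begin{equation}\label{eq:step}
\sigma_r\sigma_{r+tc}=T(c,2tr/r^2).
\end{equation}
So the numbers $t$ for which $r+tc$ is a root form a group $k(r)\ZZ$ with $k(r)>0$. We call $k(r)$ the \emph{step} of $r$ at $c$. It depends only on the $W_c$-orbit of $r$ modulo $\QQ c$.

\section{Necessary conditions at the cusps}\label{sec:nec}

\begin{lemma}\label{lem:simplicial}
If $X_\Gamma$ is smooth outside its vertex, then $\Gamma$ is simplicial.
\end{lemma}

\begin{proof}
Let $\Gamma_c$ be the stabilizer of an isotropic vector $c$. The function $(z,c)$ identifies $\cL$ with $\mathcal T\times\CC^*$, where $\mathcal T$ is the future tube, and $\Gamma_c$ acts on the first factor only. The other elements stabilizing $\QQ c$ act on the second factor by $-1$. So near a non-zero point above the cusp, $X_\Gamma$ is the product of a disc and the germ at infinity of $\mathcal T/\Gamma_c$. That germ is therefore smooth, and Theorem \ref{th:VS} applies.
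\end{proof}

Until the end of \S\ref{sec:class} we assume that $\Gamma$ is simplicial and that $l:=n-2\geq3$. The image of $W_c$ in $\Orth(c^\perp/c)$ has finite covolume, so it is arithmetic. Hence the ideal vertices of its chambers correspond to the isotropic planes of $V$ containing $c$. Such planes exist by Meyer's theorem.

We use the list of non-compact hyperbolic Coxeter simplices \cite[\S6.9]{Hum90}. For $n=5,\dots,10$ it contains $9,12,3,4,4,3$ diagrams with $n$ nodes, and for $n>10$ it contains none. These diagrams are connected, and every edge is simple (label $3$) or double (label $4$). Modulo squares, the norm of a root is unchanged along a simple edge and is multiplied by $2$ along a double edge. This excludes one diagram, the hexagon with a single double edge.

\subsection{One-dimensional cusps}
Fix an isotropic plane $P\subset V$. The walls through an ideal vertex of a simplex form a connected affine diagram. So the roots in $P^\perp$ project to an irreducible root system $\Phi$ of rank $l$ in $P^\perp/P$. Its Coxeter type is $A_l$, $B_l$, $D_l$, $E_l$ or $F_4$, and we call it the \emph{type} of $P$. We identify $A_3$ with $D_3$.

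Put $\Delta=\Phi$ in the simply laced cases, and let $\Delta$ be the long roots, of type $D_l$, in the other two. Rescale the form so that $\Delta$ has norm $2$. Every root is orthogonal to some non-zero $c\in P$, so every root has a rational multiple of norm $1$ or $2$. From now on roots are normalized in this way.

Lifting simple roots of $\Phi$ to roots, we obtain $P^\perp=E\oplus P$ with $\Phi\subset E$. Let $L=\ZZ\Delta$. If $\Delta=D_l$ we write $\Delta=\{\pm e_i\pm e_j\}$ in an orthonormal basis and put
$$\theta=e_1+e_2,\qquad h=\tfrac12(e_1+\dots+e_l).$$

The roots in $P^\perp$ form an elliptic root system in the sense of Saito \cite{Sai85}, as follows. The set $\Lambda=\{q\in P:\alpha+q\text{ is a root}\}$ does not depend on $\alpha\in\Delta$, because $W(\Delta)$ is transitive on $\Delta$. It is a group, because two roots of norm $2$ with product $-1$ add up to a root. By \eqref{eq:step} it is a lattice of rank two. The roots of norm $2$ in $P^\perp$ form the set $\Delta+\Lambda$.

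In type $B_l$ the remaining roots in $P^\perp$ are $\pm e_i+S$, where $0\in S\subset P$. Applying $T(q,\theta)$ to $e_1+s$ gives $S+\Lambda=S$. Applying $\sigma_{e_1+s}$ to $e_2-e_1$ gives $2S\subset\Lambda$. We put $\nu(P)=|S/\Lambda|\leq4$.

Let $[\ ,\ ]$ be a symplectic form on $P$ which is unimodular on $\Lambda$. After choosing an isotropic complement of $P$ in $E^\perp$, we write vectors of $V$ as triples $(p,\lambda,q)\in P\times E\times P$, with
$$\bigl((p,\lambda,q),(p',\lambda',q')\bigr)=[p,q']+[p',q]+(\lambda,\lambda').$$
The subspaces $E$ and $P$ are the second and third factors. We call $\lambda$ the \emph{$E$-part}. A \emph{cusp of $P$} is a primitive vector $c\in\Lambda$. A vector $v\perp c$ has $p=mc$, and we call $m$ its \emph{level} at $c$. Then
\begin{equation}\label{eq:unip}
T(c,v)q=q-m[c,q]c\qquad(q\in P).
\end{equation}

\begin{lemma}\label{lem:move}
Let $c,c'$ be a basis of $\Lambda$ and let $r=(mc,\lambda,q)$ be a root with $m\neq0$. Suppose that $\lambda'=\lambda+ma$ has norm $r^2$, where $a\in L^\vee$. Then an isometry of $V$ maps $r$ to $(mc,\lambda',0)$. It fixes $P$ pointwise, and it preserves $\Delta+\Lambda$ and the $E$-parts of vectors orthogonal to $c'$. In type $B_l$ it preserves the sets $\pm e_i+S$ if $a\in\ZZ^l$ or $S=\frac12\Lambda$.
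\end{lemma}

\begin{proof}
We may assume $[c,c']=1$. The map $T(c',a)$ adds $[p,c']a$ to the $E$-part, and it sends $v\in P^\perp$ to $v-(a,v)c'$. It sends $r$ to some $(mc,\lambda',q')$, and comparing norms gives $q'\in\QQ c$. Now apply the isometry $(p,\lambda,q)\mapsto(p,\lambda,q+tp)$ with a suitable $t$.
\end{proof}

\subsection{The extra root}
Let $c$ be a cusp of $P$, and take $\delta\in\Lambda$ with $[c,\delta]=1$. Modulo $\QQ c$, the roots in $P^\perp$ form an affine root system. Let $\alpha_0,\dots,\alpha_l$ be its usual simple roots. If $\Phi$ is simply laced, their diagram is $\widetilde\Phi$. In type $B_l$ we have $\alpha_i=e_i-e_{i+1}$ for $0<i<l$, $\alpha_l=e_l$, and
$$\alpha_0=\delta-\theta\ \text{ if }[c,S]=\ZZ\ \ (\text{diagram }\widetilde B_l),\qquad \alpha_0=\tfrac12\delta-e_1\ \text{ otherwise}\ \ (\text{diagram }\widetilde C_l).$$
Sorting the classes $s\in S/\Lambda$ by the value of $[c,s]$ modulo $\ZZ$ gives
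\begin{equation}\label{eq:nu}
\nu(P)=\sum_{\alpha_i^2=1}1/k(\alpha_i).
\end{equation}

The chamber of $W_c$ with walls $\alpha_0,\dots,\alpha_l$ has one further simple root, which we write as $-r$. We call $r=(mc,\lambda,q)$ the \emph{extra root} at $c$. The diagram determines the numbers $(r,\alpha_i)\geq0$, and hence $m>0$ and $\lambda$. In these terms the list of simplices says the following.

(i) If $P$ has type $A$, $B$ or $D$, then $r$ is of one of four kinds. We also call this the \emph{kind} of $c$.
\begin{center}
\begin{tabular}{cccll}
kind & $r^2$ & $m$ & $\lambda$ & affine diagram\\ \hline
I & 2 & 1 & $0$ or minuscule; $0$ or $e_1$ for $\widetilde B_l$ & $\widetilde A_l$ $(l\leq7)$; $\widetilde B_l,\widetilde D_l$ $(l\leq8)$\\
II & 2 & 2 & $\theta$; also $e_1$ if $l=3$ & $\widetilde B_l,\widetilde C_l,\widetilde D_l$ $(l=3,4)$\\
III & 1 & 1 & $0$, $e_1$, $h$ or $h-e_l$ & $\widetilde B_l,\widetilde C_l,\widetilde D_l$ $(l=3,4)$\\
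IV & 1 & 2 & $h$ & $\widetilde C_l$ $(l=3,4)$
\end{tabular}
\end{center}
Only those $\lambda$ with all $(r,\alpha_i)\geq0$ occur. In kind IV the diagram is a cycle, with $r$ joined to $\alpha_0$ and $\alpha_l$ by simple edges.

(ii) Apart from the excluded hexagon, five diagrams have no ideal vertex as in (i). Two are the chains $[3,3,3,4,3]$ and $[3,3,4,3,3]$, whose ideal vertices have type $\widetilde F_4$. The other three have a single ideal vertex, of type $\widetilde E_l$, with $r^2=2$, $m=1$ and $\lambda=0$.

We call $P$ \emph{good} in either of two cases:
\begin{itemize}
\item $P$ has type $A$, $B$ or $D$ and has no cusp of kind IV;
\item no isotropic plane of $V$ has type $A$, $B$ or $D$.
\end{itemize}

\begin{lemma}\label{lem:two}
Let $c$ be a cusp of kind I, II or III, or any cusp of a good plane. There is a root $\rho_c\perp c$ of norm $2$ and level $m(c)\in\{1,2\}$, with $E$-part in $\Delta+m(c)L^\vee$, such that the roots of norm $2$ in $c^\perp$ are exactly the vectors of norm $2$ in
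$$N_c=\ZZ\rho_c+L+\Lambda.$$
Each of them has step $1$ and has odd product with some vector of $N_c$. If $m(c)=2$, then $L=D_3$ or $D_4$. In kinds I and II one can take $\rho_c=r$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the set of simple roots of norm $j$. The union of the $W(\Pi_1)$-translates of the simplex is bounded by walls of norm $2$ and is crossed by none. So it is a chamber for the roots of norm $2$, with simple roots $W(\Pi_1)\Pi_2$.

In all diagrams concerned, each component of $\Pi_1$ is a chain $s_1,\dots,s_k$ of simple edges. It is attached to the rest by one double edge, from $s_1$ to some $\alpha\in\Pi_2$, and different chains are attached to different nodes. The orbit of $\alpha$ consists of the $k+1$ mutually orthogonal roots $\alpha+2s_1+\dots+2s_j$, $0\leq j\leq k$. Thus the new chamber has finite volume and $n$ walls. It is a simplex with a simply laced diagram, and its vertex $P$ has type $\widetilde\Delta$.

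Let $\rho_c$ be the extra root of this simplex. By (i) and (ii) its level and $E$-part are as stated; for $l=3$ note that $e_1=-e_2-e_3+2h$. In kinds I and II we get $\rho_c=r$, since $r\perp\Pi_1$. The roots of a simply laced hyperbolic simplex group are all the vectors of norm $2$ in its root lattice \cite[Proposition 5.10]{Kac90}, which here is $N_c/\ZZ c$. They are all conjugate to elements of $\Delta$ under reflections preserving $N_c$. So they have step $1$, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $P$ have type $B_l$, and let $r=(mc,\lambda,q)$ be the extra root at $c$.
\begin{enumerate}
\item Every root in $c^\perp$ has level $jm$ and $E$-part in $j\lambda+\ZZ^l$ for some $j\in\ZZ$. In particular, a root of level $2$ has $E$-part outside $\ZZ^l$ if and only if $c$ is of kind IV.
\item Suppose that $r$ is joined to some $\alpha_i$ by a simple edge. If $v\perp c$ is a root with the same norm and level as $r$, then $W_c$ is generated by $\sigma_v$ and the reflections in the roots of $P^\perp$.
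\end{enumerate}
\end{lemma}

\begin{proof}
We work modulo $\QQ c$. By \eqref{eq:int}, the simple roots span a $W_c$-invariant lattice. This gives (1).

For (2), use the affine Weyl group to arrange $(v,\alpha_i)\geq0$ for all $i$. The root $-v$ has coefficient $1$ at the simple root $-r$, so $\mu=r-v$ is a non-negative combination of the $\alpha_i$. From $0=r^2-v^2=(r,\mu)+(v,\mu)$ we get $(r,\mu)=(v,\mu)=0$. Hence $\mu^2=0$ and $\mu\in\QQ\delta$. Since $(r,\delta)\neq0$, we have $\mu=0$. So the stated reflections generate a group with the same image as $W_c$ in $\Orth(c^\perp/c)$. Because of the simple edge, this group moves every root of $c^\perp$ into some $\alpha_i+\QQ c\subset P^\perp$. It therefore contains all reflections of $W_c$.
\end{proof}

\section{Classification of simplicial groups}\label{sec:class}

We call $\Gamma$ \emph{standard} if it is conjugate to a group between $\tO(N)$ and $\Orth^+(N)$ for one of the 17 lattices of Theorem \ref{mth1}.

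We use two classical facts. The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, $-1$ generate $\Gamma(2)$, whose three cusps are distinguished modulo $2$. The matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$, $-1$ generate $\Gamma_0(4)$, whose cusps are $\infty$, $0$ and $\frac12$.

\begin{proposition}\label{prop:good}
If there is a good plane, then $\Gamma$ is standard.
\end{proposition}

\begin{proof}
Let $P$ be good. By \eqref{eq:step}, $T(c,\rho_c)\in\Gamma$ for every cusp $c$ of $P$. By \eqref{eq:unip}, these elements induce on $\Lambda$ a group containing $\Gamma(2)$ up to sign. So $m(c)$ depends only on $c$ modulo $2\Lambda$. Choose a basis of $\Lambda$ with $[c_1,c_2]=1$ and
$$m(c_1)\leq m(c_2)\leq m(c_1+c_2),$$
and put $m_i=m(c_i)$. Conjugate $\Gamma$ as in Lemma \ref{lem:move}, first for $\rho_{c_2}$ and then for $\rho_{c_1}$. Using also $W(\Delta)$, we find $y\in\QQ$ such that
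$$r_1=(m_1c_1,\alpha,0)\quad\text{and}\quad r_2=(m_2c_2,\alpha',yc_2)$$
are roots for all $\alpha,\alpha'\in\Delta$. Since $r_2$ has step $1$, we may assume $0\leq y<1$. By \eqref{eq:int}, the product $(r_1,r_2)=m_1y+(\alpha,\alpha')$ is an integer.

Suppose $y\neq0$. Then $y=\frac12$ and $m_1=m_2=m(c_1+c_2)=2$. For $\alpha'=-\alpha$ we have $(r_1,r_2)=-1$, so $\gamma=(2c_1+2c_2,0,\frac12c_2)$ is a root. It has level $2$ at $c_1+c_2$, so $N_{c_1+c_2}=\ZZ\gamma+L+\Lambda$. All products of $\gamma$ with this lattice are even, contrary to Lemma \ref{lem:two}. Hence $y=0$.

The $p\in P$ such that $(p,\alpha,0)$ is a root for all $\alpha\in\Delta$ form a group, for the same reason as $\Lambda$ does. This group contains $\Lambda'=\ZZ m_1c_1+\ZZ m_2c_2$. Let
$$N=\Lambda'\times L\times\Lambda\cong U(m_1)\oplus U(m_2)\oplus L.$$
Let $c$ be any cusp of $P$. Our choice of basis gives $m(c)c\in\Lambda'$. Conversely, the roots of norm $2$ in $c^\perp$ have level divisible by $m(c)$. So $\Lambda'\cap\QQ c=\ZZ m(c)c$. The root $(m(c)c,\alpha,0)$ generates $N_c$ modulo $L+\Lambda$, and therefore $N_c=N\cap c^\perp$.

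Every vector is orthogonal to some cusp of $P$. So the roots of norm $2$ are exactly the vectors of norm $2$ in $N$. They span $N$, hence $\Gamma<\Orth^+(N)$. By (i), (ii) and Lemma \ref{lem:two}, $N(-1)$ is one of the 17 lattices. By Theorem \ref{th:known}, $\Gamma$ contains its discriminant kernel.
\end{proof}

\begin{proposition}\label{prop:exc}
Up to conjugacy, there are at most three non-standard simplicial groups generated by reflections for $n=5$, at most two for $n=6$, and none for $n\geq7$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be such a group. By Proposition \ref{prop:good}, there is a plane of type $A$, $B$ or $D$, and every such plane has a cusp of kind IV. So $l\in\{3,4\}$, and all these planes have type $B_l$. Let $P$ be one of them, let $c_1$ be a cusp of kind IV, and let $c_2\in\Lambda$ satisfy $[c_1,c_2]=1$. The extra root at $c_1$ has norm $1$, so it has the form
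\begin{equation}\label{eq:d}
d=\bigl(2c_1,\ h,\ \tfrac{4-l}{16}c_2+yc_1\bigr).
\end{equation}
Note that $\sigma_{e_1}d=d-e_1$ is also a root. The roots $d,\alpha_0,\alpha_l$ have the same step, since they are connected by simple edges. By \eqref{eq:nu}, either $\nu(P)=4$ and $k(d)=\frac12$, or $\nu(P)=2$ and $k(d)=1$.

\smallskip
\emph{Case 1: some such plane has $\nu(P)=4$.} Then $S=\frac12\Lambda$, and every cusp of $P$ has diagram $\widetilde C_l$. So Lemma \ref{lem:gen}(2) applies at every cusp.

Suppose that $c_2$ is of kind IV, with extra root $d'$. Replacing $d$ by $d+\frac12c_1$ or by $d-e_1$ changes $(d,d')\in\frac12\ZZ$ by $-1$ or by $-\frac12$. So we can reach $(d,d')=-\frac12$. Then $d+d'$ is a root of level $2$ at $c_1+c_2$ with $E$-part in $\ZZ^l$. By Lemma \ref{lem:gen}(1), $c_1+c_2$ is not of kind IV.

We may therefore choose $c_2$ of kind II or III. By Lemma \ref{lem:move}, we may assume that
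\begin{equation}\label{eq:r}
r=(2c_2,\theta,0)\qquad\text{or}\qquad r=(c_2,e_1,0),
\end{equation}
respectively, is a root. In both cases $\beta=(2c_2,\theta,0)$ is a root; in the second it equals $\sigma_r(e_2-e_1)$. Take $d$ as in \eqref{eq:d}. Then $(d,\beta)=1-2y$ is an integer. As $k(d)=\frac12$, we may take $y=0$. Now $d-\beta$ is a root of level $2$ at $c_1-c_2$ with $E$-part $h-\theta$, so this cusp is of kind IV.

Let $\Gamma'$ be generated by the reflections in $d$, $r$ and the roots of $P^\perp$. By Lemma \ref{lem:gen}(2), it contains $W_{c_1}$, $W_{c_2}$ and $W_{c_1-c_2}$. It thus contains $T(c_1,d)$ and $T(c_2,\beta)$, which induce $\Gamma(2)$ on $\Lambda$ up to sign. So $\Gamma'$ contains $W_c$ for every cusp $c$ of $P$, and hence every reflection of $\Gamma$. Therefore $\Gamma=\Gamma'$. All generators of $\Gamma'$ have been determined, apart from the choice in \eqref{eq:r}. Case 1 thus gives at most two groups for each $l$.

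\smallskip
\emph{Case 2: all such planes have $\nu(P)=2$.} Suppose first that $l=4$. Deleting $\alpha_2$ from the hexagon at $c_1$ leaves a second diagram $\widetilde C_4$, with end nodes $\alpha_1$ and $\alpha_3$. To normalize its plane we double the form. The middle nodes then have norm $2$ and step $1$, so $c_1$ is primitive in the new lattice $\Lambda$. The roots $\frac12\alpha_1$ and $\frac12\alpha_3$ have norm $1$ and step $\frac12$. By \eqref{eq:nu} this plane has $\nu=4$, a contradiction. So $l=3$.

Choose $c_2$ with $S=\Lambda\cup(\frac12c_2+\Lambda)$. A cusp $c\equiv c_2\bmod2\Lambda$ has diagram $\widetilde B_3$, and $k(\alpha_3)=\frac12$ there. Two possibilities for its extra root $r$ are excluded.
\begin{itemize}
\item In kind II with $\lambda=e_1$, deleting $\alpha_3$ leaves $\widetilde A_3$. But no plane has type $A_3$.
\item In kind III with $\lambda\in\{0,e_1\}$, deleting $\alpha_1$ or $\alpha_0$ leaves $\widetilde C_3$ with end nodes $r$ and $\alpha_3$. By \eqref{eq:nu}, its plane has $\nu>2$.
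\end{itemize}
So $c$ is of kind I, of kind II with $\lambda=\theta$, or of kind III with $\lambda=h$. Lemma \ref{lem:gen}(2) applies in all three cases.

We claim that $c_2$ or $c_2+2c_1$ is of kind I. Suppose that one of them, say $c$, is of kind III, with extra root $r$. Replacing $d$ by $d+c_1$ or by $d-e_1$ changes $(d,r)$ by $-1$ or by $-\frac12$, so both values $\mp\frac12$ can be reached. The roots $r\pm d$ so obtained have level $1$ at $c\pm2c_1$ and $E$-part in $\ZZ^3$. By Lemma \ref{lem:gen}(1), the cusps $c\pm2c_1$ are of kind I, as claimed.

Suppose next that both cusps are of kind II, and let $r$ be the extra root at $c_2$. The same replacements change $(d,r)\in\ZZ$ by $-2$ and by $-1$, so we can reach $(d,r)=-1$. Then $\sigma_dr=r+2d$ is a root of norm $2$ and level $2$ at $c_2+2c_1$, with $E$-part $\theta+(\pm1,1,1)\notin D_3$. This contradicts Lemma \ref{lem:two}, and the claim is proved.

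We may thus assume that $c_2$ is of kind I. By Lemma \ref{lem:move} with $a\in\ZZ^3$, we may assume that $r=(c_2,\theta,0)$ is a root. With $d$ as in \eqref{eq:d}, the product $(d,r)=1-y$ is an integer. As $k(d)=1$, we may take $y=0$. Then $d-r$ is a root of norm $1$ and level $1$ at $2c_1-c_2$, with $E$-part outside $\ZZ^3$. So this cusp is of kind III.

The reflections in $d$, $r$ and the roots of $P^\perp$ therefore generate a group containing $W_{c_1}$, $W_{c_2}$ and $W_{2c_1-c_2}$. It contains $T(c_2,r)$ and $T(c_1,2d)$, which induce $\Gamma_0(4)$ up to sign in the basis $c_2,c_1$. The three cusps just named represent all cusps of $\Gamma_0(4)$. As in Case 1, this explicit group is $\Gamma$. Case 2 thus gives at most one group, and it has $n=5$.
\end{proof}

\section{Construction of the free algebras}\label{sec:con}

\subsection{The standard groups}\label{sec:standard}

\begin{proposition}\label{prop:count}
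Every standard group generated by reflections has a free algebra. For $n=5,\dots,10$ there are $30,30,3,4,4,3$ conjugacy classes of such groups, and different classes have different weights.
\end{proposition}

\begin{proof}
Choose free generators of $M_*(\tO(N))$ whose span is stable under the finite group $G=\Orth^+(N)/\tO(N)$. A reflection of $\Orth^+(N)$ fixes a hypersurface of $X_{\tO(N)}$ pointwise, so it acts on this span trivially or as a reflection. The first claim follows from \cite{ST54,Che55}. Conversely, by Theorem \ref{th:Wang}, the preimage of a reflection subgroup of $G$ is generated by reflections.

If $L\neq A_3,D_4$, the groups are listed in \cite[Theorem 4.4]{Wan21}. They are the eleven discriminant kernels, and the groups $\Orth^+(N)$ for $L=D_5,\dots,D_8$. This gives $1,3,4,4,3$ groups for $n=6,\dots,10$. Their weights are distinct \cite[Tables 1, 2]{WW23}. For $n=6$ the weights are $4,6,7,8,9,10,12$.

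Now let $N$ be in Table \ref{tab:weights}. The order of $G$ is the ratio of the products of the two lists of weights. It follows that $G$ is the full orthogonal group of the discriminant form. This is $\{\pm1\}\times\mathrm{Sp}_{2j}(2)$ for $L=A_3$ and $\Orth^-_{2j+2}(2)$ for $L=D_4$, where $j$ is the number of summands $U(2)$. The reflections outside $\tO(N)$ induce the transvections in elements of order two and odd norm. With these transvections as reflections, $G$ is the Weyl group shown in the table.

So $G$ acts on the generators by its reflection representation plus a trivial one. Comparing the two lists gives the weight $w$ in which each factor acts, shown in square brackets. For a reflection subgroup of that factor with degrees $d_i$, the corresponding weights $w,\dots,w$ are replaced by the $wd_i$.

The Weyl groups of $A_1,A_2,A_4,A_5,E_6$ have $2,3,7,11,21$ conjugacy classes of reflection subgroups, and these are distinguished by their degrees. This gives the last column of the table. Comparing the resulting weights, one finds just two coincidences, and both come from conjugate groups.

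The first is between the full groups of rows 4 and 6. They agree because the lattice of row 6 is the dual of that of row 4, rescaled by $2$.

The second is between $A_3\subset A_4$ in row 5 and $D_5\subset E_6$ in row 6, with weights $2,4,6,8,10,12,16$. Let $N\supset N'$ be the lattices of these rows, and put $\Gamma=\Orth^+(N)\cap\Orth^+(N')$. This group contains $\tO(N')$. Its image in $W(E_6)$ is the stabilizer $W(D_5)$ of one of the 27 non-zero isotropic classes. On the other hand, $N^\vee(2)\cong N$. The discriminant kernel of $N^\vee(2)$ acts trivially on $N/2N^\vee$, so it preserves $N'\supset2N^\vee$ and lies in $\Gamma$. Hence $\Gamma$ also occurs in row 5.

We obtain $2+6+22=30$ classes for $n=5$ and $1+3+7+21-2=30$ for $n=6$.
\end{proof}

\subsection{Explicit branch divisors}
The exceptional algebras will be finite extensions of known ones. We recognize them by the following lemma.

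\begin{lemma}\label{lem:cover}
Let $\Gamma$ be an arithmetic group with $n\geq4$, and let $\cL'$ be either $\cL$ or a mirror. Let $Y$ be a normal irreducible affine cone with positive integral weights and $\dim Y=\dim\cL'$. Suppose that $\pi|_{\cL'}=f\circ\phi$, where $\phi:\cL'\dashrightarrow Y$ is meromorphic, $f:Y\to X_\Gamma$ is a morphism, both respect weights, and $f^{-1}(0)=\{0\}$. Then $\phi$ is holomorphic, and $\CC[Y]\cong M_*(\Gamma')$ for an arithmetic group $\Gamma'$ acting on $\cL'$.
\end{lemma}

\begin{proof}
Since $\pi$ has discrete fibres, $\phi$ is dominant. Since $f$ is finite, $\CC[Y]$ is finite over the ring $A$ of restrictions of modular forms to $\cL'$. So the components of $\phi$ are holomorphic, and they have finite orbits under the arithmetic group induced on $\cL'$ by its stabilizer in $\Gamma$. Let $\Gamma'$ be the finite index subgroup fixing $\phi$. Then $A\subset\CC[Y]\subset M_*(\Gamma')$. The last ring is finite over $A$, because the forms of positive weight in $A$ have no common zero on the Baily--Borel compactification for $\Gamma'$.

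Suppose that $\phi(z)=\phi(z')$ with $z\in\cL'$ very general. Then $z'=gz$ for some $g\in\Gamma$. By generality of $z$, the element $g$ preserves $\cL'$ and fixes $\phi$. So $X_{\Gamma'}\to Y$ is finite and birational. It is an isomorphism because $Y$ is normal.
\end{proof}

Consider the following pairs of polynomials in $t$, where subscripts denote weights.
\begin{center}
\begin{tabular}{llcll}
 & $M$ & weight of $t$ & $a(t)$ & $b(t)$\\ \hline
(a) & $2U\oplus4A_1(-1)$ & 2 & $t^3+a_4t+a_6$ & $b_4t^4+b_6t^3+\dots+b_{12}$\\
(b) & $2U\oplus2A_1(-1)$ & 2 & $t^3+a_4t+a_6$ & $b_8t^2+b_{10}t+b_{12}$\\
(c) & $U\oplus U(2)\oplus D_4(-1)$ & 4 & $a_2t^2+a_6t+a_{10}$ & $t^5+b_8t^3+\dots+b_{20}$
\end{tabular}
\end{center}
Let $\mathfrak d$ be the product of $\disc(b)$, $\disc(a^2-b)$ and the leading coefficient of $b$. The K3 surfaces in the next proof, and their moduli spaces, were studied by Clingher and Malmendier \cite{CM20}. The use of K3 periods to describe free algebras follows \cite{Vin10}. We give a proof because we need the branch divisor.

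\begin{proposition}\label{prop:K3}
In each case the coefficients of $a$ and $b$ can be identified with free generators of $M_*(\Orth^+(M))$ in such a way that $\mathfrak d$ is the reduced equation of the branch divisor of $\pi$.
\end{proposition}

\begin{proof}
Let $B=\CC^{n+1}$ be the space of pairs $(a,b)$. Consider the Weierstrass surface
$$y^2=x\bigl(x^2+2a(t)x+b(t)\bigr)$$
over $\mathbb P^1$, with the $2$-form $\omega=dx\wedge dt/y$ of weight $-1$. It is a K3 surface with rational double points unless $b=0$, or $(t-t_0)^2\mid a$ and $(t-t_0)^4\mid b$ for some $t_0$. These exceptions have codimension at least two.

Where $\mathfrak d\neq0$, the singularities are one $A_1$ over each zero of $b$, and one point over $t=\infty$, of type $D_8$, $D_{12}$, $E_7$ in cases (a), (b), (c). For a general member, the only non-zero torsion section is $x=y=0$. So the torsion sections and fibre components span a primitive $2$-elementary lattice. Its rank, length and parity invariant are $(14,4,1)$, $(16,2,1)$ and $(14,4,0)$, respectively. By \cite{Nik80}, its orthogonal complement is $M$.

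The periods of $\omega$ define a map $\wp:\{\mathfrak d\neq0\}\to\cL/\Orth^+(M)$, which lifts locally to $\cL$. By simultaneous resolution after finite base change, $\wp$ extends holomorphically over all members with rational double points. By Hartogs' theorem it induces a graded homomorphism $M_*(\Orth^+(M))\to\CC[B]$.

The fibres of $\wp$ are countable, by the Torelli theorem and because a K3 surface has countably many elliptic fibrations with section. So the homomorphism is injective. By Theorem \ref{th:known} both rings have the same Hilbert series, so it is an isomorphism.

The local lifts show that $\pi$ is unramified where $\mathfrak d\neq0$. Hence the reduced equation of the branch divisor divides $\mathfrak d$. By Theorem \ref{th:Wang} it has weight $112$, $88$ or $160$. The weight of $\mathfrak d$ is $48+60+4$, $20+60+8$ or $80+80$, which is the same.
\end{proof}

We shall use repeatedly that a meromorphic function on $\cL$ of even weight, all of whose zeros and poles have even order, is a square. This holds because $\pi_1(\cL)$ is generated by a loop in a $\CC^*$-orbit.

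\begin{lemma}\label{lem:sqrt}
The zeros $t_j$ of $b$ and the zeros $x_i$ of $a^2-b$ are single-valued meromorphic functions on $\cL$. Each difference $x_i-t_j$ is a square.
\end{lemma}

\begin{proof}
Around a general point of either discriminant, the monodromy of the zeros is a transposition, and $\pi$ has ramification index two there. The monodromy along a $\CC^*$-orbit is trivial, as $t$ has integral weight. This proves the first claim.

The pairs $(a,b)$ with a common zero form an irreducible hypersurface. At its general point, that zero is a simple zero of $b$. Since $b(x_i)=a(x_i)^2$, the function $x_i-t_j$ vanishes to even order along every divisor. Poles occur only where the leading coefficient of $b$ vanishes. That coefficient divides $\mathfrak d$, so the poles have order two.
\end{proof}

\subsection{The exceptional groups}

\begin{proposition}\label{prop:five}
Each of the five lists in Theorem \ref{mth1}(B) is the list of weights of a free algebra $M_*(\Gamma)$.
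\end{proposition}

\begin{proof}
\emph{Weights $(2,2,3,4,4,5,6)$.} We use case (a). Write $t_j-x_1=u_j^2$ and $b_4=\kappa^2$, and put
$$p(u)=\kappa\prod_{j=1}^4(u-u_j)=p_0(u^2)+uQ_1(u^2).$$
Then $p(u)p(-u)=b(x_1+u^2)$. In particular $p(0)^2=a(x_1)^2$, and we choose the sign of $\kappa$ so that $p(0)=a(x_1)$. Define monic polynomials $Q_2$ and $Q_3$, of degrees $2$ and $3$, by
$$tQ_2=a(x_1+t)-p_0(t),\qquad Q_3=a(x_1+t)+p_0(t).$$
The coefficients of $Q_1$, $Q_2$, $Q_3$ have weights $(3,5)$, $(2,4)$, $(2,4,6)$, and
\begin{equation}\label{eq:Q}
a(x_1+t)=\tfrac12(Q_3+tQ_2),\qquad b(x_1+t)=\tfrac14(Q_3-tQ_2)^2-tQ_1^2.
\end{equation}
The $t^2$-coefficient of the first equation expresses $x_1$ linearly in these coefficients. So \eqref{eq:Q} defines a morphism $f$ from the space $\CC^7$ of triples $(Q_1,Q_2,Q_3)$ to the space of pairs $(a,b)$.

If $b=0$, then $Q_1=0$ and $Q_3=tQ_2$, because $t$ is not a square. If moreover $a=t^3$, then $(x_1+t)^3=tQ_2$, so $x_1=0$ and $Q_2=t^2$. Thus $f^{-1}(0)=\{0\}$, and Lemma \ref{lem:cover} applies.

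\smallskip
\emph{Weights $(2,2,2,2,3,3,4)$.} By \eqref{eq:Q} we have $(a^2-b)(x_1+t)=t(Q_2Q_3+Q_1^2)$. So $\xi=x_2-x_1$ satisfies $Q_2(\xi)Q_3(\xi)=-Q_1(\xi)^2$. The triples with a common zero have codimension two in $\CC^7$. Hence $Q_2(\xi)$ and $Q_3(\xi)$ vanish on no common divisor of $\cL$, and we can write
$$Q_2(\xi)=v^2,\qquad Q_3(\xi)=-w^2,\qquad Q_1(\xi)=vw.$$
The functions $\xi$, $v$, $Q_2'(\xi)$, $Q_3''(\xi)$, $w$, $Q_1'$, $Q_3'(\xi)$ have weights $2,2,2,2,3,3,4$. By Taylor's formula, the coefficients of the $Q_i$ are polynomials in them. If $(Q_1,Q_2,Q_3)=(0,t^2,t^3)$, then $\xi^5=0$ and all seven coordinates vanish. Lemma \ref{lem:cover} applies again.

\smallskip
\emph{Weights $(2,3,4,4,5,6)$ and $(2,2,2,3,3,4)$.} Restrict the two constructions to a mirror on which $b_4=0$. By \eqref{eq:Q}, the $t^2$-coefficient of $Q_3-tQ_2$ vanishes there. In both systems of coordinates this coefficient is a non-zero linear form of weight $2$. Apply Lemma \ref{lem:cover} with $Y$ the hyperplane that it defines.

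\smallskip
\emph{Weights $(2,2,3,4,5,6)$.} We use case (c), where the $x_i$ and $t_j$ are holomorphic. Write $x_i-t_1=\zeta_i^2$ for $1\leq i\leq5$. Let $s_k$ be the $k$-th elementary symmetric function of the $\zeta_i$; it has weight $2k$. Write $a(t_1+t)=a_2t^2+a_6't+a_{10}'$. Then
\begin{equation}\label{eq:zeta}
b(t_1+t)=(a_2t^2+a_6't+a_{10}')^2+\prod_{i=1}^5(t-\zeta_i^2).
\end{equation}
The constant term vanishes, so we can choose the signs of the $\zeta_i$ with $s_5=a_{10}'$. Now restrict to a mirror $\cL'$ on which $t_1$ is a double zero of $b$, renumbering the $t_j$ beforehand if necessary. There the coefficient of $t$ vanishes as well, which means
$$s_4^2=2s_5(s_3-a_6').$$
The functions $s_1,\dots,s_5,a_2,a_6'$ determine $(a,b)$. So they map $\cL'$, with discrete fibres, to the six-dimensional hypersurface given by this equation. On that hypersurface the locus $s_5=s_3-a_6'=0$ has codimension two. Hence on $\cL'$ we can write
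$$s_5=v^2,\qquad 2(s_3-a_6')=w^2,\qquad s_4=vw.$$
The functions $a_2,s_1,w,s_2,v,s_3$ have weights $2,2,3,4,5,6$. For arbitrary values of these six coordinates, the right side of \eqref{eq:zeta} is a monic quintic divisible by $t^2$. Translating $t$ to remove its quartic term gives a morphism $f$ from $\CC^6$ to the space of pairs $(a,b)$. Over the origin we have $a=0$, and the quintic is a fifth power, hence equal to $t^5$. So all six coordinates vanish, and Lemma \ref{lem:cover} applies.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{mth1}, and of Theorem \ref{mth2} for $n\geq5$]
If $M_*(\Gamma)$ is free, then $\Gamma$ is generated by reflections and simplicial, by Theorem \ref{th:Wang} and Lemma \ref{lem:simplicial}. This applies to the five groups of Proposition \ref{prop:five}. They are pairwise non-conjugate, since their weights differ. Each has a generator of weight $2$ and two generators of odd weight, so by \S\ref{sec:standard} none of them is standard.

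Hence the bounds of Proposition \ref{prop:exc} are attained. Every simplicial reflection group is therefore standard or conjugate to one of these five. All these groups have free algebras, by Propositions \ref{prop:count} and \ref{prop:five}. The same two propositions give the number of classes and show that the weights distinguish them.
\end{proof}

In particular, the five exceptional groups are exactly the groups given by explicit reflections in the proof of Proposition \ref{prop:exc}.

\begin{proof}[Proof of Theorem \ref{mth2} for $n=4$]
We use case (b). There $(a,b)\mapsto a^2-b$ is an isomorphism onto the space of monic sextics without $t^5$-term. Suppose that $x_i+x_j+x_k=0$ for distinct $i,j,k$. Then $a^2-b=g_1g_2$, with monic cubics $g_1,g_2$ that have no $t^2$-term. It follows that $a=\frac12(g_1+g_2)$ and $b=\frac14(g_1-g_2)^2$, so $\disc(b)=0$. At a general point of this hyperplane the six zeros are distinct. By Proposition \ref{prop:K3}, the function $x_i+x_j+x_k$ therefore has double zeros on $\cL$, and it is a square (compare \cite{Mat93}).

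Take the six linear forms with $ijk=123,\,124,\,345,\,346,\,561,\,562$, and write them as $y_1^2,\dots,y_6^2$. They span the linear forms on $\{\sum x_i=0\}$, and their sum is zero. By Lemma \ref{lem:cover}, there is an arithmetic group $\Gamma$ with
$$M_*(\Gamma)\cong\CC[y_1,\dots,y_6]/(y_1^2+\dots+y_6^2).$$
This algebra is not free. The cone $X_\Gamma$ is smooth outside its vertex, so $\Gamma$ is simplicial by Lemma \ref{lem:simplicial}. The punctured cone is simply connected, and so is $\cL/\Gamma$, whose complement has codimension at least two. By \cite{Arm68}, $\Gamma$ is generated by stabilizers of points of $\cL$. These stabilizers are generated by reflections, because $\cL/\Gamma$ is smooth.
\end{proof}

\begin{remark}
Wang conjectured that a reflection group has a free algebra whenever one of its finite index subgroups does \cite[Conjecture 5.2]{Wan21}. For $n\geq5$ this follows from Theorem \ref{mth2}. Indeed, by \cite{FT04}, enlarging a discrete hyperbolic reflection group of finite covolume cannot increase the number of walls of its chamber. So an arithmetic group containing a simplicial one is simplicial. The conjecture is also closely related to Xu's recent theorem that a normal variety with a finite smooth cover has quotient singularities \cite{Xu26}, which we have not used.
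\end{remark}

\end{document}
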